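\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,left=28mm,right=28mm,top=24mm,bottom=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem*{theoremD}{Theorem D}

\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\Adm}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\GL}{\operatorname{GL}}
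\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal H\!\mathit{om}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\rad}{\operatorname{rad}}

\title[Positive complexes on algebraic stacks]
{Positive Complexes on Algebraic Stacks: Presentability with Reductive Stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\X$ be an algebraic stack of finite type with affine diagonal over an
algebraically closed field of characteristic zero, and suppose that it has a
quasi-projective good moduli space. Call a perfect complex positive if every
irreducible representation occurring in a closed fibre has positive
alternating multiplicity there. We prove that every sufficiently large
multiple of a positive complex has the stabilizer characters of a vector
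bundle. The threshold is the dimension of the moduli space. This gives a
necessary and sufficient condition for $\X$ to be a quotient stack of
geometric invariant theory. The condition holds for every stack of
Bridgeland semistable objects with quasi-projective good moduli space. For
Deligne--Mumford stacks, singular or not, we obtain algebraic regular bundles
whose rank depends only on the dimension and the stabilizer orders. The proof
moves the defects of a complex onto hyperplane sections in general position
and cancels them by one general map from a bundle on their union.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

An algebraic stack is \emph{presentable} if it is equivalent to $[W/\GL_r]$
for an algebraic space $W$. A presentation amounts to a vector bundle on whose
fibres the stabilizers act faithfully. Geometric invariant theory starts from
a presentation and produces a moduli space. Many moduli spaces are now
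constructed directly from the stack \cite{AHLH}, and no presentation comes
with them. The natural objects on such stacks are perfect complexes. We give
a condition under which a complex can be exchanged for a bundle.

Fix an algebraically closed field $k$ of characteristic zero. Let $\X$ be an
algebraic stack of finite type over $k$, with affine diagonal and with a good
moduli space $\pi:\X\to X$ in the sense of \cite{Alper}. Over a closed point
$x\in X$ lies a unique closed point of $\X$, and its stabilizer $G_x$ is
reductive. For a perfect complex $F$ on $\X$, let $F_x$ be the derived
restriction to $BG_x$, and put
\[
 \chi_x(F)=\sum_i(-1)^i[H^i(F_x)]\in R(G_x).
\]
A perfect complex $P$ is \emph{positive} if, for every $x$, each irreducible
representation occurring in some $H^i(P_x)$ has positive multiplicity in
$\chi_x(P)$. In that case $\chi_x(P)$ is an actual representation.

\begin{theoremA}
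Suppose that $X$ is a quasi-projective scheme of dimension at most $n$, and
let $P$ be a positive perfect complex on $\X$. For every $N\geq\max\{n,1\}$
there is a vector bundle $E$ on $\X$ with
\[
 E_x\cong\chi_x(P)^{\oplus N}
\]
as a $G_x$-representation, for every closed point $x\in X$.
\end{theoremA}

\begin{corollaryB}
Suppose that $X$ is quasi-projective. Then $\X$ is presentable if and only if
it has a positive perfect complex $P$ for which every $\chi_x(P)$ is faithful.
In this case
\[
 \X\simeq[W/\GL_r],\qquad X=W/\!\!/\GL_r,
\]
for a quasi-projective scheme $W$ with a linearized ample line bundle for
which all points are semistable.
\end{corollaryB}

The stack may be singular or nonreduced, and the dimension of the stabilizers
may jump. We do not assume that $P$ has a global resolution by bundles.

On a moduli stack of complexes, positivity is supplied by the central charge.
Let $\mathcal D$ be the bounded derived category of a smooth projective
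variety, or an admissible subcategory of it. Let $\sigma$ be a numerical
stability condition on $\mathcal D$ \cite{Bridgeland} with the support
property. Write $\M$ for the stack of $\sigma$-semistable objects of a fixed
class and phase.

\begin{corollaryC}
Suppose that $\M$ is an open substack of finite type of the stack of
complexes of \cite{Lieblich}, and that it has a quasi-projective good moduli
space. Then $\M\simeq[W/\GL_r]$, with $W$ as in Corollary B.
\end{corollaryC}

For the existence of the good moduli space see \cite[Section~7]{AHLH}, and for
the positivity of its natural divisor class see \cite{BM}.

When the stabilizers are finite we construct a positive complex ourselves.
Following \cite{BL}, call a bundle \emph{regular} if its fibre at every $x$ is
a positive multiple of $k[G_x]$. For $n,B\geq1$ put
\begin{equation}\label{eq:rank}
 L=\operatorname{lcm}(1,\ldots,B),\qquad
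 I=L^{2B^{n-1}+1},\qquad
 R_{\mathrm{alg}}(n,B)=n\,I^{3^{n-1}}.
\end{equation}

\begin{theoremD}
Let $\X$ be a separated Deligne--Mumford stack of finite type over $k$ with
quasi-projective coarse space. If $\dim\X\leq n$ and $|G_x|\leq B$ for all
$x$, then $\X$ has an algebraic regular bundle of rank
$R_{\mathrm{alg}}(n,B)$.
\end{theoremD}

In particular, a torsion Brauer class on any quasi-projective $k$-scheme is
represented by an Azumaya algebra whose degree is bounded in terms of the
dimension and the period (Corollary~\ref{cor:azumaya}).

Regular bundles of uniformly bounded rank on topological orbispaces are due to
Pardon \cite{Pardon}. Becerra and Lupercio obtained an explicit rank by
realizing virtual classes with large multiplicities \cite{BL},
\cite[Corollary~2.3]{BLII}, and they raised the problem of such realizations
in the algebraic and holomorphic categories. Theorems A and D are algebraic
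counterparts of their two steps. In algebraic geometry, Gabber's theorem
\cite{Gabber,deJong} is equivalent to the presentability of $\mu_\ell$-gerbes
over quasi-projective schemes \cite[Theorem~3.6]{EHKV}. Together with the work
of Kresch and Vistoli, it gives presentability of smooth separated
Deligne--Mumford stacks with quasi-projective coarse space \cite{KV,Kresch}.
With reductive stabilizers, presentations exist \'etale locally on $X$, by
Alper, Hall and Rydh \cite{AHR}. The survey \cite{AHL} discusses the global
problem. The contributions of this paper are the global theorem for stabilizers
of positive and varying dimension, and the uniform rank in the presence of
singularities.

We first treat affine $X$. There the class of $P$ in a suitable Grothendieck
group makes the local bundles stably isomorphic on overlaps, and multiples of
them glue. This follows the pattern of Gabber's affine argument \cite{Gabber}.
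For general $X$ we apply the affine case to Jouanolou's variety of pairs
consisting of a point and a hyperplane missing it \cite{Jouanolou}. The
extension method of Thomason and Trobaugh \cite{TT} then gives a bounded
family of complexes $F_\lambda$, indexed by hyperplanes, such that $F_\lambda$
is a bundle away from the hyperplane section $D_\lambda$.

Take the sum of many general members of this family. At any point at most $n$
of the summands fail to be bundles. Spreading singularities in this way is an
idea from de Jong's proof of Gabber's theorem \cite{deJong}. That proof then
cancels them using tensor powers of twisted sheaves, which would not preserve
the set of irreducible representations in our setting. We use instead a bundle
$Q$ on a thickening of the union of the hyperplane sections, obtained by
induction on the dimension. A general map from a shift of $Q$ kills the defect
if $Q$ is larger than the defect, and creates no new one if $Q$ is smaller than
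the sum of the remaining summands. Both inequalities can be met because the
threshold in Theorem A does not depend on the thickening.

For Theorem D, Matzri's bound on symbol length \cite{Matzri} gives regular
bundles of rank $I$ locally in the Nisnevich topology. Their class satisfies
$e^2=Ie$, and this identity bounds the orders of the differentials in the
descent spectral sequence. Descent spectral sequences were applied to the index
of a Brauer class by Antieau \cite{Antieau}.

The ample line bundle on $X$ is used throughout. We prove nothing about moduli
spaces that are only algebraic spaces, or about the holomorphic category, and
we make no claim that \eqref{eq:rank} is close to optimal.

\section{Admissible complexes}\label{sec:admissible}

In Sections~\ref{sec:admissible}--\ref{sec:divisors}, the data $\X$, $X$ and
$P$ are as in Theorem A. The letter $Y$ denotes a quasi-projective $k$-scheme
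with a morphism to $X$, and $\X_Y=\X\times_XY$. We keep the names $\pi$ and $P$
after base change. Points of schemes are closed points until
Section~\ref{sec:regular}.

\subsection{Good moduli spaces}

We recall some facts from \cite[Proposition~4.7, Theorem~4.16 and
Sections~9, 12]{Alper}. The map $\pi:\X_Y\to Y$ is a good moduli space. It is
surjective and closed, and $\pi_*$ is exact and preserves coherence. The fibre
over $y\in Y$ is the fibre over its image in $X$. Hence $P$ is positive on
$\X_Y$. Since the diagonal is affine, quasi-coherent sheaves have no higher
direct images under $\pi$. Perfect complexes on $\X_Y$ are therefore compact
\cite[Section~4]{HR}, and vector bundles are projective when $Y$ is affine.

A closed subset of $\X_Y$ that meets $\pi^{-1}(y)$ contains the closed point
over $y$. Thus an open condition which holds at that point holds over a
neighbourhood of $y$. We say that a perfect complex $F$ has \emph{amplitude}
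in $[a,b]$ if every $F_y$ has its cohomology in these degrees. Then $F$ has
Tor-amplitude in $[a,b]$, and the fibre of the sheaf $\HH^b(F)$ at the closed
point over $y$ is $H^b(F_y)$. A complex of amplitude $[0,0]$ is a vector bundle.

For a bundle $E$ and a coherent sheaf $\HH$, exactness of $\pi_*$ gives a
surjection
\begin{equation}\label{eq:lifting}
 \pi_*\sHom(E,\HH)\longrightarrow\Hom_{G_y}(E_y,\HH|_{BG_y}).
\end{equation}

Choose a line bundle $\OO(1)$ on $Y$ with sections $s_0,\ldots,s_r$ whose
nonvanishing loci are affine and cover $Y$. For affine $Y$ we take
$\OO(1)=\OO$. Let $F',F$ be perfect. A morphism $F'\to F$ over $\{s_i\neq0\}$
extends to $\X_Y$ after multiplication by a power of $s_i$. Consequently, for
all large $l$, some finite-dimensional subspace of $\Hom(F'(-l),F)$ generates
the coherent sheaf
\begin{equation}\label{eq:generation}
 \HH^0\bigl(R\pi_*R\sHom(F',F)\bigr)(l).
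\end{equation}

\begin{lemma}[General maps]\label{lem:general}
Let $\dim Y\leq n$, let $F',F$ be perfect complexes on $\X_Y$, and let
$\Lambda\subset\Hom(F',F)$ be a finite-dimensional subspace. Fix $j$. Suppose
that for every $y$ the set
\[
 \{u\in\Lambda:H^j(\cone(u)_y)\neq0\}
\]
is empty or has codimension greater than $n$. Then a general $u\in\Lambda$
satisfies $H^j(\cone(u)_y)=0$ for all $y$.
\end{lemma}

\begin{proof}
The cone of the tautological map is a perfect complex on $\X_Y\times\Lambda$.
The locus where its derived fibre has nonzero $H^j$ is closed. So is the image
$Z$ of this locus in $Y\times\Lambda$, and the fibres of $Z\to Y$ are the sets
in the statement. Hence $\dim Z<\dim\Lambda$, and $Z$ does not dominate
$\Lambda$.
\end{proof}

We always verify the hypothesis by the following count. Let $V,V'$ be
representations of a reductive group $G$, with irreducible multiplicities
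$v_\rho\geq v'_\rho$. The noninjective maps in $\Hom_G(V',V)$, and the
nonsurjective maps in $\Hom_G(V,V')$, have codimension
\begin{equation}\label{eq:codimension}
 \min\{v_\rho-v'_\rho+1:v'_\rho>0\}.
\end{equation}

\subsection{Generators and rank reduction}

Let $S_y$ be the set of irreducible constituents of $\chi_y(P)$. A perfect
complex $F$ on $\X_Y$ is \emph{admissible} if all constituents of all
$H^i(F_y)$ belong to $S_y$, for every $y$. Positivity says that $P$ is
admissible and that each $\rho\in S_y$ has multiplicity at least one in
$\chi_y(P)$. Admissible complexes form a thick triangulated category
$\Adm(Y)$. They are stable under pullback in $Y$ and under tensor product with
perfect complexes from $Y$.

A \emph{generator} over $Y$ is an admissible vector bundle $E$ such that
every $\rho\in S_y$ occurs in $E_y$, for every $y$.

\begin{lemma}[Resolutions]\label{lem:resolution}
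Suppose that $E$ is a generator over $Y$. Then every class in $K_0(\Adm(Y))$
is a difference of classes of admissible bundles. If $Y$ is affine, every
admissible bundle is a summand of some $E^{\oplus q}$, and $K_0(\Adm(Y))$ is
the Grothendieck group of admissible bundles under direct sum.
\end{lemma}

\begin{proof}
Let $F$ be admissible, with amplitude in $[a,b]$. By \eqref{eq:lifting} and
\eqref{eq:generation}, there is a map
\[
 E(-l)^{\oplus q}[-b]\longrightarrow F
\]
which is surjective on $H^b$ of every fibre. If $a<b$, its cone is admissible
with amplitude in $[a,b-1]$. If $a=b$, then $F$ is a shifted admissible
bundle. Induction shows that admissible bundles generate $\Adm(Y)$ as a
triangulated category.

Let $Y$ be affine. For an admissible bundle $F$, the surjection
$E^{\oplus q}\to F$ splits. There are no higher extensions between bundles, so
$\Adm(Y)$ is the bounded homotopy category of admissible bundles. This gives
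the description of $K_0$.
\end{proof}

The next lemma is an equivariant form of Serre's splitting argument
\cite{Serre}. It plays the role of the Stiefel estimate in
\cite[Lemma~3.1]{BL}.

\begin{lemma}[Rank reduction]\label{lem:reduction}
Suppose that a generator over $Y$ exists, and let $N\geq\max\{\dim Y,1\}$.
Then there is a generator $E$ with $E_y\cong\chi_y(P)^{\oplus N}$ for all $y$.
If $Y$ is affine, it can be chosen with $[E]=N[P]$ in $K_0(\Adm(Y))$.
\end{lemma}

\begin{proof}
Write $[P]=[A]-[C]$ with $A$ and $C$ admissible bundles. By
\eqref{eq:lifting} and \eqref{eq:generation}, for large $l$ there is a
finite-dimensional space of maps $C(-l)^{\oplus N}\to A^{\oplus N}$ which
surjects onto $\Hom_{G_y}(C_y^{\oplus N},A_y^{\oplus N})$ for every $y$. A
constituent of $C_y$ belongs to $S_y$, so its multiplicity in $A_y^{\oplus N}$
exceeds that in $C_y^{\oplus N}$ by at least $N$. By \eqref{eq:codimension}
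and Lemma~\ref{lem:general}, a general map is injective on all closed fibres.
Its cokernel $E$ is a bundle with the required fibres. For affine $Y$ the twist
is trivial, and $[E]=N[A]-N[C]$.
\end{proof}

Theorem A is therefore equivalent to the existence of one generator over $X$.

\section{Affine patching and extension}\label{sec:affine}

\begin{lemma}\label{lem:local}
Generators exist \'etale locally on $Y$.
\end{lemma}

\begin{proof}
Fix $y$ and put $G=G_y$. By \cite[Theorem~4.12]{AHR}, after replacing $Y$ by an
affine \'etale neighbourhood of $y$ we have $\X_Y=[\Spec A/G]$, and the closed
point over $y$ is a fixed point. Let $b$ be the top degree of $H^*(P_y)$.
Shrink $Y$ so that $P$ has no cohomology sheaves above degree $b$. By
\eqref{eq:lifting} and projectivity there is a map
$\OO\otimes H^b(P_y)[-b]\to P$ inducing the identity on $H^b$ at $y$. The fibre
of its cone at $y$ has cohomology $H^i(P_y)$ for $i<b$, and zero otherwise.

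Repeat this with the cone. After finitely many steps the fibre at $y$ is zero,
so the complex is zero over a neighbourhood of $y$. At every point $y'$ of this
neighbourhood, $\chi_{y'}(P)$ is the restriction of $\chi_y(P)$ to
$G_{y'}\subset G$. Hence $\OO\otimes\chi_y(P)$ is a generator there.
\end{proof}

\begin{proposition}[Affine bases]\label{prop:affine}
If $Y$ is affine, a generator over $Y$ exists.
\end{proposition}

\begin{proof}
Suppose first that generators exist Zariski locally. Let $\mathfrak a$ be the
set of $f\in\OO(Y)$ for which a generator over $Y_f$ exists. This set generates
the unit ideal and is stable under multiplication by $\OO(Y)$. It suffices to
show that it is stable under addition. For $f,g\in\mathfrak a$, replace $Y$ by
$Y_{f+g}$, so that $Y=Y_f\cup Y_g$.

Fix $N\geq\max\{\dim Y,1\}$. Lemma~\ref{lem:reduction} gives generators $E$ over
$Y_f$ and $E'$ over $Y_g$, each of class $N[P]$. By
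Lemma~\ref{lem:resolution}, there is an admissible bundle $C$ over $Y_{fg}$
with $E\oplus C\cong E'\oplus C$. Iteration gives
$E^{\oplus q}\oplus C\cong E'^{\oplus q}\oplus C$ for every $q$. Choose $q$ so
that $C$ is a summand of both $E^{\oplus q}$ and $E'^{\oplus q}$ over $Y_{fg}$.
Adding the two complements in turn, we obtain
\[
 E^{\oplus2q}\cong E^{\oplus q}\oplus E'^{\oplus q}\cong E'^{\oplus2q}
 \qquad\text{over }Y_{fg}.
\]
Gluing along this isomorphism gives a generator over $Y$.

In general, take an affine \'etale cover as in Lemma~\ref{lem:local}. There is
a finite locally free surjection $Y'\to Y$ which factors through this cover
Zariski locally on $Y'$ \cite[Tag~02LH]{Stacks}. The first case gives a
generator $E'$ over $Y'$. Its direct image on $\X_Y$ is a vector bundle. The
fibre of this bundle at $y$ has a nonempty filtration whose quotients are fibres
$E'_{y'}$ at points $y'$ above $y$. It is therefore a generator.
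\end{proof}

We next adapt \cite[Proposition~5.2.2]{TT} to admissible complexes. We use the
following theorem of Thomason \cite[Theorem~2.1]{Thomason}. Let $\mathcal T'$
be a strictly full triangulated subcategory of an essentially small
triangulated category $\mathcal T$. Suppose that it is \emph{dense}, that is,
every object of $\mathcal T$ is a summand of an object of $\mathcal T'$. Then
an object belongs to $\mathcal T'$ exactly when its class lies in the image of
$K_0(\mathcal T')\to K_0(\mathcal T)$.

\begin{lemma}[Extension]\label{lem:extension}
Let $V\subset Y$ be open. An object of $\Adm(V)$ extends to $\Adm(Y)$ if its
class lies in the image of $K_0(\Adm(Y))$.
\end{lemma}

\begin{proof}
Let $j:\X_V\to\X_Y$ be the inclusion, and let $\mathcal T'\subset\Adm(V)$
consist of the objects that extend. Choose sections $f_1,\ldots,f_m$ of line
bundles on $Y$ with common zero set $Y\setminus V$. Let $K_l$ be the homotopy
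fibre of the map from $\OO_Y$ to the Koszul complex of $f_1^l,\ldots,f_m^l$.
Then $K_l|_V\simeq\OO_V$, and the colimit of the duals of the $K_l$ is the
\v Cech complex of $V$. By compactness,
\[
 \Hom(j^*F_1,j^*F_2)=\varinjlim_l\Hom(F_1\otimes K_l,F_2)
 \qquad(F_1,F_2\in\Adm(Y)).
\]
Thus cones of morphisms in $\mathcal T'$ extend, and $\mathcal T'$ is
triangulated. By Thomason's theorem it remains to prove density.

Suppose that $Y$ is affine, with generator $E$, and let $F\in\Adm(V)$. Cover
$V$ by finitely many principal open subsets of $Y$. On each of their
intersections $Y_f$, the complex $F$ lies in the thick subcategory generated by
$E$, by Lemma~\ref{lem:resolution}. The direct image of $E$ from $Y_f$ is
$E[1/f]$. The \v Cech resolution therefore puts $Rj_*F$ in the localizing
subcategory generated by the compact object $E$. Hence $Rj_*F$ is a filtered
homotopy colimit of objects $F_\alpha\in\Adm(Y)$. Its restriction $F$ is the
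colimit of the $j^*F_\alpha$. Since $F$ is compact, it is a summand of one of
them. This proves the lemma for affine $Y$.

For general $Y$, let $U\subset Y$ be an affine open subset. The object
$F\oplus F[1]$ has class zero, so its restriction to $U\cap V$ extends to $U$.
By gluing, $F\oplus F[1]$ extends to $U\cup V$. Repeating this for a finite
affine cover of $Y$ proves density.
\end{proof}

Take the sections $s_0,\ldots,s_r$ of $\OO(1)$ on $X$ chosen in
Section~\ref{sec:admissible}. For $\lambda\in\PP^r$ put
$s_\lambda=\sum\lambda_is_i$, and let $D_\lambda\subset X$ be its zero scheme.

\begin{proposition}[A bounded family]\label{prop:family}
There are integers $N_0,c,\gamma_0\geq1$ and complexes $F_\lambda\in\Adm(X)$,
for $\lambda\in\PP^r$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $F_\lambda$ is a vector bundle over $X\setminus D_\lambda$.
\item $\chi_x(F_\lambda)=N_0\chi_x(P)$ for every $x\in X$.
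\item $F_\lambda$ has amplitude in $[-c,c]$, and
$\dim H^*((F_\lambda)_x)\leq\gamma_0$ for every $x\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put
\[
 J=\{(x,\lambda)\in X\times\PP^r:s_\lambda(x)\neq0\}.
\]
The sections $s_i$ define an affine morphism $X\to\PP^r$, and $J$ is the
inverse image of the complement of an ample divisor in $\PP^r\times\PP^r$.
Hence $J$ is affine. Proposition~\ref{prop:affine} and
Lemma~\ref{lem:reduction} give a generator over $J$ of class $N_0[P]$, for some
$N_0\geq1$. By Lemma~\ref{lem:extension} it extends to an object
$F\in\Adm(X\times\PP^r)$. Let $F_\lambda$ be the derived restriction of $F$ to
$\X\times\{\lambda\}$.

Property (i) holds by construction, and (iii) holds because $F$ is a perfect
complex on a quasi-compact stack. For fixed $x$, the isotypic parts of $F$ on
$BG_x\times\PP^r$ are perfect complexes on $\PP^r$. Their ranks are constant,
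so $\chi_x(F_\lambda)$ is independent of $\lambda$. Computing it at a point
$(x,\lambda)\in J$ gives (ii).
\end{proof}

\section{Cancellation along divisors}\label{sec:divisors}

Let $t$ be a section of a power of $\OO(1)$ on $X$ whose pullback to $\X$ is a
nonzerodivisor. Write $D\subset X$ for its zero scheme and $i:\X_D\to\X$ for the
inclusion. If $Q$ is a vector bundle on $\X_D$, then $i_*Q$ is perfect. Its
fibre is zero off $D$. At $x\in D$ we have
\begin{equation}\label{eq:twofibres}
 H^{-1}((i_*Q)_x)\cong Q_x\cong H^0((i_*Q)_x),
\end{equation}
and there is no other cohomology. Here and below we trivialize at $x$ the line
bundles coming from $X$, on which $G_x$ acts trivially. In particular
$\chi_x(i_*Q)=0$, and $i_*Q$ is admissible if $Q$ is. A morphism
$u:i_*Q(-l)[-b]\to F$ induces two maps
\[
 u_x^{b}:Q_x\longrightarrow H^b(F_x),\qquad
 u_x^{b-1}:Q_x\longrightarrow H^{b-1}(F_x).
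\]

\begin{lemma}[Maps from a divisor]\label{lem:divisor}
Let $F$ be a perfect complex on $\X$ with amplitude in $[a,b]$, and suppose that
$t\,\HH^b(F)=0$. For all large $l$ there is a finite-dimensional subspace
$\Lambda\subset\Hom(i_*Q(-l)[-b],F)$ with the following properties at every
$x\in D$.
\begin{enumerate}[label=(\roman*)]
\item The map $\Lambda\to\Hom_{G_x}(Q_x,H^b(F_x))$, $u\mapsto u_x^b$, is
surjective.
\item If $F[b-1]$ is a vector bundle over a neighbourhood of $x$, the map
$\Lambda\to\Hom_{G_x}(Q_x,H^{b-1}(F_x))$, $u\mapsto u^{b-1}_x$, is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:generation}, it suffices to realize a prescribed map of fibres by a
morphism $i_*Q[-b]\to F$ over an affine neighbourhood of $x$. Work over such a
neighbourhood, with $\OO(1)$ trivialized. Duality for the Cartier divisor $\X_D$
gives
\[
 R\sHom(i_*Q,F)=i_*(Q^\vee\otimes K),\qquad K=Li^*F[-1].
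\]
Since $Q$ is projective, morphisms $u:i_*Q[-b]\to F$ correspond to sheaf maps
$\varphi:Q\to\HH^b(K)$. The triangle of multiplication by $t$ on $F$ gives an
exact sequence
\[
 0\longrightarrow\HH^{b-1}(F)/t\longrightarrow\HH^b(K)
  \longrightarrow\HH^b(F)\longrightarrow0,
\]
where surjectivity uses $t\,\HH^b(F)=0$. The composite of $\varphi$ with the
right-hand map is $\HH^b(u)$, whose fibre is $u_x^b$. Now \eqref{eq:lifting}
and exactness of $\pi_*$ prove (i).

In case (ii) we may assume that $V=F[b-1]$ is a bundle, so that $\HH^b(K)=V/tV$.
On a smooth affine chart where $Q$ is free, $i_*Q[-b]$ is represented by
$t:\widetilde Q\to\widetilde Q$ in degrees $b-1$ and $b$, with $\widetilde Q$
free. Up to sign, $u$ is given in degree $b-1$ by a lift $\widetilde Q\to V$ of
$\varphi$. Hence $u_x^{b-1}=\pm\varphi_x$, and \eqref{eq:lifting} proves (ii).
\end{proof}

We prove Theorem A by induction on $n$. For $n=0$ the scheme $X$ is affine, and
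Proposition~\ref{prop:affine} and Lemma~\ref{lem:reduction} apply. For the rest
of this section let $n\geq1$, and assume the theorem for all stacks and positive
complexes with moduli space of dimension less than $n$.

Call $\lambda\in\PP^r$ \emph{good} if $s_\lambda$ is a nonzerodivisor on $\X$ and
$\dim D_\lambda<n$. It is enough that $D_\lambda$ avoid the generic points of $X$
and the images of the associated points of a smooth atlas of finite type. The
linear system has no base points, so a general $\lambda$ is good.

\begin{lemma}[Two-term complexes]\label{lem:twoterm}
There is an integer $\beta$ such that, for every good $\lambda$, some
$F'_\lambda\in\Adm(X)$ has amplitude in $[0,1]$, satisfies \textup{(i)} and
\textup{(ii)} of Proposition~\ref{prop:family}, and has
\[
 \dim H^1((F'_\lambda)_x)\leq\beta\qquad(x\in X).
\]
\end{lemma}

\begin{proof}
Let $w$ be an upper bound for the rank of $P$. Suppose that $F$ is admissible and
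is a vector bundle over $X\setminus D_\lambda$. Suppose also that its amplitude
is in $[a,b]$, with $b\geq1$, and that $\dim H^*(F_x)\leq\gamma$ for all $x$.
Some power $t$ of $s_\lambda$ kills $\HH^b(F)$. Its zero scheme $D$ has dimension
less than $n$, so the induction hypothesis gives a bundle $Q$ on $\X_D$ with
\[
 Q_x\cong\chi_x(P)^{\oplus(\gamma+n)}.
\]
Each constituent of $H^b(F_x)$ has multiplicity at most $\gamma$ there, and at
least $\gamma+n$ in $Q_x$. By Lemma~\ref{lem:divisor}(i),
\eqref{eq:codimension} and Lemma~\ref{lem:general}, there is a morphism
$u:i_*Q(-l)[-b]\to F$ with every $u_x^b$ surjective. Its cone is admissible,
agrees with $F$ off $D_\lambda$, and has the same classes $\chi_x$. By
\eqref{eq:twofibres}, passing to the cone replaces the bounds $[a,b]$ and
$\gamma$ by
\begin{equation}\label{eq:step}
 [\min\{a,b-2\},\,b-1]\qquad\text{and}\qquad\gamma+2(\gamma+n)w.
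\end{equation}

The dual $P^\vee$ is positive, and $F_\lambda^\vee$ is admissible for it. Apply
the construction $c$ times to $F_\lambda^\vee$, reaching amplitude $[-c,0]$.
Dualize to obtain an admissible complex with amplitude in $[0,c]$. Then apply the
construction for $b=c,\ldots,2$. By \eqref{eq:step} the lower bound remains zero,
and the final amplitude is in $[0,1]$. The number of steps and the successive
bounds on dimension depend only on $c$, $\gamma_0$, $n$ and $w$.
\end{proof}

\begin{proof}[Proof of Theorem A]
With $\beta$ as in Lemma~\ref{lem:twoterm}, put
\begin{equation}\label{eq:constants}
 q=n\beta+n,\qquad m=q+2n.
\end{equation}
Choose good parameters $\lambda_1,\ldots,\lambda_m$ such that no $n+1$ of the
divisors $D_{\lambda_j}$ have a common point. A general choice has this property.
Set
\[
 F=\bigoplus_{j=1}^mF'_{\lambda_j}.
\]
Let $t$ be a positive power of $s_{\lambda_1}\cdots s_{\lambda_m}$ which kills
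$\HH^1(F)$, and let $D$ be its zero scheme. The induction hypothesis gives a
bundle $Q$ on $\X_D$ with $Q_x\cong\chi_x(P)^{\oplus q}$. Apply
Lemma~\ref{lem:divisor} to each summand of $F$, with $b=1$ and a common $l$. The
direct sum of the resulting spaces is a subspace
\[
 \Lambda\subset\Hom(i_*Q(-l)[-1],F).
\]
For $u\in\Lambda$ with cone $E$, and for $x\in D$, the long exact sequence gives
\begin{equation}\label{eq:cone}
 H^1(E_x)=\operatorname{coker}u_x^1,\qquad H^{-1}(E_x)=\ker u_x^0.
\end{equation}
The only other possible cohomology is in degree zero. Off $D$, the cone equals
$F$ and is a bundle.

Fix $x\in D$. At most $n$ summands of $F$ contribute to $H^1(F_x)$, so its
dimension is at most $n\beta$. Its constituents belong to $S_x$, and each has
multiplicity at least $q$ in $Q_x$. The space $\Lambda$ surjects onto
$\Hom_{G_x}(Q_x,H^1(F_x))$. Hence the set of $u$ for which $u_x^1$ is not
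surjective has codimension at least
\[
 q-n\beta+1=n+1.
\]

Let $V$ be the sum of the fibres $(F'_{\lambda_j})_x$ over those $j$ with
$x\notin D_{\lambda_j}$. It is a direct summand of $H^0(F_x)$, and it contains at
least $m-n$ copies of $\chi_x(P)$. By Lemma~\ref{lem:divisor}(ii), composing
$u_x^0$ with the projection to $V$ maps $\Lambda$ onto $\Hom_{G_x}(Q_x,V)$. Hence
the set of $u$ for which $u_x^0$ is not injective has codimension at least
\[
 (m-n)-q+1=n+1.
\]

By \eqref{eq:cone} and Lemma~\ref{lem:general}, the cone $E$ of a general $u$ is a
vector bundle. Its fibres have class $\chi_x(F)=mN_0\chi_x(P)$, so it is a
generator over $X$. Lemma~\ref{lem:reduction} now gives the required bundle for
every $N\geq n$, and completes the induction.
\end{proof}

\section{Frames and moduli of complexes}\label{sec:frames}

\begin{proof}[Proof of Corollary B]
If $\X\simeq[W/\GL_r]$, the standard representation gives a vector bundle with
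faithful fibres, and every vector bundle is positive.

Conversely, Theorem A gives a bundle $E$ for which every $E_x$ is faithful.
Adding trivial bundles on the connected components, we may assume that $E$ has
constant rank $r$. Let $W\to\X$ be its frame bundle, so that $\X\simeq[W/\GL_r]$.
Over an affine \'etale neighbourhood of $x$, write the stack as $[\Spec A/G_x]$.
By \eqref{eq:lifting}, the identity of $E_x$ lifts to a map $\OO\otimes E_x\to E$.
This is an isomorphism after shrinking the neighbourhood. There $W$ is the
quotient of $\Spec A\times\GL_r$ by the reductive subgroup $G_x\subset\GL_r$,
which is an affine scheme.

Thus $W\to X$ is affine and of finite type. In particular $W$ is a
quasi-projective scheme. The pullback of $\OO(1)$ is ample and linearized, and the
invariant sections $s_i$ have affine nonvanishing loci covering $W$. So all
points are semistable. Since $\pi_*\OO_\X=\OO_X$, the quotient is $X$.
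\end{proof}

\begin{remark}
Some condition beyond quasi-projectivity of $X$ is needed. A $\mathbb G_m$-gerbe
is presentable only if its class is torsion \cite[Theorem~3.6]{EHKV}, and there
are nontorsion classes on normal surfaces.
\end{remark}

\begin{proof}[Proof of Corollary C]
Let $Z$ be the smooth projective variety, so that $\mathcal D\subset D^b(Z)$. The
objects of $\M$ have no negative extensions with one another. Their $\Hom$
functors in families are therefore represented by affine schemes over the base,
and $\M$ has affine diagonal.

A semistable object degenerates to the sum of its Jordan--H\"older factors. Hence
a closed point $x$ of $\M$ has the form
\[
 \bigoplus_iV_i\otimes E_i,\qquad G_x=\prod_i\GL(V_i),
\]
where the $V_i$ are nonzero vector spaces and the $E_i$ are pairwise
nonisomorphic stable objects of the given phase.

Let $\Gamma$ be the lattice for which the support property holds. It is a quotient
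of the numerical Grothendieck group of $\mathcal D$. Write $z:\Gamma\to\mathbb C$
for the central charge and $v$ for the fixed class. For every stable factor $E_i$
we have $0<z(E_i)/z(v)\leq1$. By the support property, only finitely many classes
in $\Gamma$ occur as classes of such factors. The real linear form
$\operatorname{Re}(z/z(v))$ is positive on them, and so is a nearby rational form.
The Euler pairing on the numerical Grothendieck group is nondegenerate. After
clearing denominators we therefore find an object $C\in\mathcal D$ with
\[
 \chi(C,E_i)>0
\]
for every stable factor of every object of $\M$.

Let $\mathcal E$ be the universal complex on $\M\times Z$, and let $P$ be the
derived direct image on $\M$ of $R\sHom(C,\mathcal E)$. It is perfect, and base
change gives
\[
 P_x=\bigoplus_iV_i\otimes R\Hom(C,E_i),\qquad
 \chi_x(P)=\sum_i\chi(C,E_i)\,[V_i].
\]
Only the standard representations $V_i$ occur in $H^*(P_x)$, and each has positive
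multiplicity in $\chi_x(P)$. Thus $P$ is positive and every $\chi_x(P)$ is faithful.
Apply Corollary B.
\end{proof}

\section{Regular classes and uniform rank}\label{sec:regular}

Let $\X$ be as in Theorem D. Its diagonal is finite and its coarse space $X$ is a
good moduli space. We use Matzri's theorem in the following form \cite{Matzri}: over
a field of transcendence degree at most $n$ over $k$, a Brauer class of prime period
$p$ is a sum of at most $p^{n-1}-1$ symbols of degree $p$. For $p\leq B$, such a class
is split by an extension of degree dividing $p^{B^{n-1}}$. Passing to splitting
fields one prime factor at a time, we obtain
\begin{equation}\label{eq:index}
 \operatorname{ind}(\alpha)\ \text{ divides }\ \operatorname{per}(\alpha)^{B^{n-1}}
\end{equation}
for every class $\alpha$ over such a field whose period has no prime factor greater
than $B$.

\begin{lemma}[Local regular bundles]\label{lem:nisnevich}
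Regular bundles of rank $I$ exist locally on $X$ in the Nisnevich topology.
\end{lemma}

\begin{proof}
Let $R$ be the henselization of $X$ at a point, which need not be closed, and let
$\kappa$ be its residue field. Over the strict henselization the stack is
$[\Spec A/G]$, with $A$ local and $G$ the geometric stabilizer, so that $|G|\leq B$.
Every bundle there has the form $\OO\otimes V$ for a representation $V$ of $G$. The
bundle $\OO\otimes k[G]$ is defined over a finite \'etale extension of $R$. Its direct
image is a regular bundle $E$ on $\X\times_X\Spec R$, of uncontrolled rank.

The algebra $\End(E)$ is finite over the henselian ring $R$, so idempotents lift from
its semisimple quotient. We obtain decompositions
\[
 E\cong\bigoplus_iE_i^{\oplus m_i},\qquad
 \End(E)/\rad\cong\prod_iM_{m_i}(\Delta_i).
\]
Here $\Delta_i$ is a division algebra of some degree $d_i$ over its centre $\kappa_i$,
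and $\kappa_i$ is finite over $\kappa$. The algebra $\Delta_i\otimes_\kappa\bar\kappa$ is
a product of matrix algebras of size $d_i$. Hence, over the strict henselization,
\[
 E_i\cong\bigoplus_{\rho\in\Omega_i}(\OO\otimes\rho)^{\oplus d_i},
\]
where the sets $\Omega_i$ partition the irreducible representations of $G$. Since $E$
is regular, all members of $\Omega_i$ have the same dimension $e_i$.

Consider the residual gerbe after base change to $\kappa_i$. On it, $E_i$ has a summand
with endomorphism algebra $\Delta_i$ which is geometrically $\rho^{\oplus d_i}$ for a
single $\rho$. Thus $\rho$ descends to a bundle twisted by $\pm[\Delta_i]$. The stabilizer
acts trivially on $(\det\rho)^{\otimes|G|}$. This is therefore a line bundle on
$\Spec\kappa_i$ twisted by $\pm e_i|G|[\Delta_i]$, and so $e_i|G|[\Delta_i]=0$. Both $e_i$
and $|G|$ divide $L$. By \eqref{eq:index}, $d_i$ divides $L^{2B^{n-1}}=I/L$. The bundle
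\[
 \bigoplus_iE_i^{\oplus Ie_i/(|G|d_i)}
\]
is thus defined, and it becomes $\OO\otimes k[G]^{\oplus I/|G|}$ over the strict
henselization. It spreads out to a regular bundle of rank $I$ over a Nisnevich
neighbourhood.
\end{proof}

\begin{proposition}[A regular virtual class]\label{prop:virtual}
There is a perfect complex $P$ of rank $I^{3^{n-1}}$ on $\X$ such that every $\chi_x(P)$
is a positive multiple of $k[G_x]$.
\end{proposition}

\begin{proof}
For $U$ \'etale over $X$, let $\mathcal K(U)$ be the nonconnective $K$-theory spectrum of
perfect complexes on $\X_U$. This is a Nisnevich sheaf of commutative ring spectra
\cite[Theorem~A]{HR}, \cite[Section~4]{HK}. The Nisnevich topos of $X$ has homotopy
dimension at most $n$ \cite[Section~3]{CM}. There is therefore a convergent multiplicative
spectral sequence
\[
 E_2^{p,q}=H^p_{\mathrm{Nis}}(X,\pi_q\mathcal K)\Longrightarrow K_{q-p}(\X),
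\]
concentrated in the columns $0\leq p\leq n$.

Two regular bundles of equal rank are isomorphic over a Zariski neighbourhood of any
closed point, by \eqref{eq:lifting}. The bundles of Lemma~\ref{lem:nisnevich} therefore
define a section $e\in E_2^{0,0}$. The tensor square of a regular bundle is regular, so
$e^2=Ie$.

Suppose that $f\in E_s^{0,0}$ satisfies $f^2=hf$ for an integer $h$. The Leibniz rule gives
$2f\,d_sf=h\,d_sf$. Multiplying by $f$ gives $hf\,d_sf=0$, and therefore
\[
 h^2d_sf=2hf\,d_sf=0.
\]
So $f'=h^2f$ belongs to $E_{s+1}^{0,0}$, and $f'^2=h^3f'$. Start with $f=e$ and $h=I$, and
apply this for $s=2,\ldots,n$. We find that the multiple of $e$ of rank $I^{3^{n-1}}$ survives.
It is the image of the class of a perfect complex $P$. The map $\chi_x$ factors through the
stalk of $\pi_0\mathcal K$ at $x$, so $P$ has the stated fibres.
\end{proof}

Every irreducible representation of $G_x$ has positive multiplicity in $\chi_x(P)$, so this
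complex is positive. Theorem A with $N=n$ gives a regular bundle of rank
$nI^{3^{n-1}}=R_{\mathrm{alg}}(n,B)$. This proves Theorem D. By Section~\ref{sec:frames}, the
single group $\GL_{R_{\mathrm{alg}}(n,B)}$ presents all stacks satisfying its hypotheses.

\begin{corollary}[Azumaya algebras]\label{cor:azumaya}
Let $X$ be a quasi-projective $k$-scheme of dimension at most $n$, where $n\geq1$. Every class
$\alpha\in H^2_{\textup{\'et}}(X,\mathbb G_m)$ with $\ell\alpha=0$, $\ell\geq1$, is represented
by an Azumaya algebra of degree $R_{\mathrm{alg}}(n,\ell)/\ell$.
\end{corollary}

\begin{proof}
Lift $\alpha$ to the class of a $\mu_\ell$-gerbe and apply Theorem D. The weight-one summand of
the regular bundle is an $\alpha$-twisted bundle of rank $R_{\mathrm{alg}}(n,\ell)/\ell$. Its
endomorphism algebra represents $\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alper}
J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

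\bibitem{AHR}
J.~Alper, J.~Hall, and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem{AHL}
J.~Alper and D.~Halpern-Leistner, \emph{The intrinsic approach to moduli theory}, arXiv:2603.21412.

\bibitem{AHLH}
J.~Alper, D.~Halpern-Leistner, and J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023), 949--1038.

\bibitem{Antieau}
B.~Antieau, \emph{Cohomological obstruction theory for Brauer classes and the period-index problem}, J. K-Theory \textbf{8} (2011), 419--435.

\bibitem{BM}
A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. \textbf{27} (2014), 707--752.

\bibitem{BL}
E.~Becerra and E.~Lupercio, \emph{Regular bundles on orbifolds: a short proof of presentability}, arXiv:2609.08125.

\bibitem{BLII}
E.~Becerra and E.~Lupercio, \emph{Regular bundles on orbifolds II: ranks and obstructions}, arXiv:2610.02555.

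\bibitem{Bridgeland}
T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

\bibitem{CM}
D.~Clausen and A.~Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. \textbf{225} (2021), 981--1076.

\bibitem{deJong}
A.~J. de~Jong, \emph{A result of Gabber}, preprint.

\bibitem{EHKV}
D.~Edidin, B.~Hassett, A.~Kresch, and A.~Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

\bibitem{Gabber}
O.~Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. 844, Springer, 1981, 129--209.

\bibitem{HR}
J.~Hall and D.~Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. \textbf{153} (2017), 2318--2367.

\bibitem{HK}
M.~Hoyois and A.~Krishna, \emph{Vanishing theorems for the negative $K$-theory of stacks}, Ann. K-Theory \textbf{4} (2019), 439--472.

\bibitem{Jouanolou}
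J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem{Kresch}
A.~Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Proc. Sympos. Pure Math. 80, Part~1, Amer. Math. Soc., 2009, 259--271.

\bibitem{KV}
A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem{Lieblich}
M.~Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. \textbf{15} (2006), 175--206.

\bibitem{Matzri}
E.~Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. \textbf{368} (2016), 413--427.

\bibitem{Pardon}
J.~Pardon, \emph{Enough vector bundles on orbispaces}, Compos. Math. \textbf{158} (2022), 2046--2081.

\bibitem{Serre}
J.-P. Serre, \emph{Modules projectifs et espaces fibr\'es \`a fibre vectorielle}, S\'eminaire Dubreil--Pisot 1957/58, expos\'e 23.

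\bibitem{Stacks}
The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Thomason}
R.~W. Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. \textbf{105} (1997), 1--27.

\bibitem{TT}
R.~W. Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\end{thebibliography}
\end{document}
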